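\documentclass[a4paper,11pt]{article}

\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}

\newcommand{\name}[1]{\textsc{#1}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rough}{\operatorname{rough}}
\newcommand{\jac}[2]{\left(\frac{#1}{#2}\right)}

\title{Greatest common divisors in parallel -- can we beat $n/\log n$?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The greatest common divisor of two integers is a standard example of something that is easy to compute, but that nobody knows how to compute quickly in parallel. For $n$-bit inputs and polynomially many processors, the best running time on a CRCW PRAM has been $O(n/\log n)$ since the work of Chor and Goldreich in 1990, whether or not randomness is allowed.

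We show that this bound is not optimal. A randomized algorithm that never errs computes the greatest common divisor in expected time $O(n\log\log n/\log^2 n)$, using $n^{1+\varepsilon}$ processors for any fixed $\varepsilon>0$. Consequently, the problem has deterministic, non-uniform circuits of polynomial size, unbounded fan-in and this depth. No unproved hypothesis is needed.

With polynomially many processors, the same time suffices for modular inverses and for the Jacobi symbol. The latter answers a question of Sorenson.
\end{abstract}

\section{Introduction}

Anyone who has carried out Euclid's algorithm by hand knows that a second person is of little help: Each division has to wait for the remainder of the one before. For the other operations of school arithmetic such an impression would be misleading. Sums, products and quotients of $n$-bit numbers can all be computed in polylogarithmic time by polynomially many processors, and so can greatest common divisors of polynomials \cite{bgh}. Whether the same holds for greatest common divisors of integers has been open since the early days of the class $\NC$ \cite{bgh,cook}.

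The known upper bounds are very far from that goal. With polynomially many processors we can try out all values of $O(\log n)$ bits at once, and this lets us shorten the two numbers by about $\log n$ bits in constant time. The resulting running time $O(n/\log n)$ is due to \name{Chor} and \name{Goldreich} \cite{chor}. It has since been reached by several other methods \cite{sorenson94,sedjelmaci,sorenson10}, but to our knowledge it has never been improved.

There is a way to gain more bits than we guess. Euclid's algorithm needs nine divisions for $1009$ and $733$. If we notice instead that $1009+2\cdot 733=3^2\cdot 5^2\cdot 11$, and that none of $3$, $5$, $11$ divides $733$, we are done at once. Only the multiplier $2$ had to be guessed, since the small primes can be tested independently of each other. \name{Adleman} and \name{Kompella} \cite{ak} introduced this use of small prime factors to parallel computation. \name{Sorenson} \cite{sorenson10} showed that with polynomially many processors it removes about $\log^2 n/\log\log n$ bits per round. However, each of his rounds performs arithmetic on $n$-bit numbers, which takes time about $\log n/\log\log n$. We are back at $n/\log n$.

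Here we show how to obtain the same gain from rounds that take constant time. We work on residues modulo small primes, and give every round its own supply of primes. The full numbers are updated only once in polylogarithmically many rounds, and on that occasion they are also randomized. As no prime is consulted twice in between, one randomization serves all of these rounds. The expected running time becomes
\[O\!\left(\frac{n\log\log n}{\log^2 n}\right).\]
This settles the question in the title for randomized machines and for circuits. It does not place the problem in $\NC$, and we obtain no improvement for uniform deterministic machines.

In \cite{sorenson10} it is asked whether the method of small prime factors can be made to compute Jacobi symbols. We shall treat these, together with modular inverses, as an application.

\section{Background}

\subsection*{Parallel machines}

We use the parallel random access machine (PRAM), for which \cite{kr} is a general reference. Synchronous processors share a memory of $O(\log n)$-bit words, and perform the usual arithmetic operations and shifts on words in unit time. Unless stated otherwise the machine is a \emph{common CRCW} PRAM: Several processors may read a cell simultaneously, and several may write to it provided that they write the same value. A randomized machine can also draw random bits. We call it \emph{Las Vegas} if its answer is always correct, so that only the running time is random.

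On this machine, the conjunction or disjunction of $m$ bits takes constant time with $m$ processors. The first $1$ in an array of $m$ bits can be found in constant time with $m^2$ processors, by letting each $1$ cross out all later positions. The EREW PRAM forbids simultaneous access. With polynomially many processors, it simulates a CRCW step in time $O(\log n)$ \cite{kr}.

Throughout, $n$ bounds the length of the inputs and is assumed to be sufficiently large. Logarithms are binary, and $L=\lceil\log n\rceil$. Integers are stored with one bit per cell.

\subsection*{Long and short arithmetic}

By a \emph{long operation} we mean an addition, subtraction, comparison, multiplication or division with remainder of $O(n)$-bit integers. Fast multiplication \cite{ss} and Newton iteration perform a long operation in polylogarithmic time with $n^{1+o(1)}$ processors. We fix an integer $c\geq 1$ such that this time is $O(L^c)$. Constant time is impossible here, as multiplication inherits the $\Omega(\log n/\log\log n)$ lower bound for parity \cite{bh}.

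A positive integer is \emph{$Y$-smooth} if all its prime factors are at most $Y$, and \emph{$Y$-rough} if none is. Every $x\geq 1$ is the product of a $Y$-smooth part and a $Y$-rough part. We denote the latter by $\rough_Y(x)$.

\begin{lemma}\label{lem:strip}
Let $Y\leq n^3$ and $1\leq x<2^n$. Given the list of primes up to $Y$, the factorization of the $Y$-smooth part of $x$ and the number $\rough_Y(x)$ can be computed in time $O(L^{c+1})$ with $Yn^{1+o(1)}$ processors.
\begin{proof}
For all $p\leq Y$ in parallel, square $p$ repeatedly until the result exceeds $x$. Go through these powers in decreasing order, and divide a copy of $x$ by each one that still divides it. This determines the exponent of $p$ with $O(L)$ long operations. Multiply the resulting prime powers along a binary tree, and divide $x$ by the product. All partial products divide $x$, so they have at most $n$ bits.
\end{proof}
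\end{lemma}

Numbers of polylogarithmic length are much cheaper to handle. The following well-known fact rests on an argument of \name{Nepomnja\v{s}\v{c}i\u{\i}} \cite{nep}.

\begin{lemma}\label{lem:short}
Let $f$ be computable in logarithmic space, and let $k$ be a constant. On inputs of at most $L^k$ bits, $f$ can be evaluated in constant time with $n^{o(1)}$ processors.
\begin{proof}
Each output bit is computed by a deterministic machine with $L^{O(1)}$ configurations. Its successor map, which we let fix the halting configurations, can be tabulated in constant time.

Let $q=\lceil\sqrt L\rceil$. From the table of any map on the configurations we obtain the table of its $q$-th iterate in constant time: Assign $q$ processors to each sequence of $q+1$ configurations, let them check that every entry is mapped to the next, and record the two ends of each sequence that passes. There are $2^{O(\sqrt L\log L)}=n^{o(1)}$ sequences. After a constant number of repetitions, the number of simulated steps exceeds the number of configurations.
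\end{proof}
\end{lemma}

Addition, division with remainder and the product of a list of integers are computable in logarithmic space \cite{cdl,hab}. We refer to these operations on $L^{O(1)}$ bits as \emph{short arithmetic}.

\subsection*{Parallel algorithms for the greatest common divisor}

The first sublinear running time, $O(n\log\log n/\log n)$, was obtained by \name{Kannan}, \name{Miller} and \name{Rudolph} \cite{kmr}. Time $O(n/\log n)$ with $n^{1+\varepsilon}$ processors is achieved by the deterministic algorithms in \cite{chor,sorenson94}. The same bounds are known for the extended greatest common divisor \cite{sedjelmaci} and for the Jacobi symbol \cite{ms}.

The randomized algorithm of \cite{ak} runs in polylogarithmic time, but needs $\exp(O(\sqrt{n\log n}))$ processors. The one in \cite{sorenson10} uses polynomially many. It takes random multiples of one number modulo the other, and removes their smooth parts. Its expected time is $O(n\log\log n/\log n)$ on an EREW PRAM and $O(n/\log n)$ on a CRCW PRAM.

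We take the use of random multiples and smooth parts from these two papers, and we rely on two further known ideas. Collecting many steps in a small matrix before touching the full numbers goes back to \name{Lehmer} \cite{lehmer}. Running a greatest common divisor computation on residues, while giving up the primes one divides by, appears in work of \name{Weber}, \name{Trevisan} and \name{Martins} \cite{wtm}.

\section{Smooth chains}

Fix a rational $\delta$ with $0<\delta\leq\frac14$, and put
\[B=\lceil n^\delta\rceil,\qquad T=2L^{c+2},\qquad u=\left\lfloor\frac{\log B}{(2c+10)\log L}\right\rfloor,\qquad h=\left\lceil\frac{B}{L^{c+4}}\right\rceil.\]
Thus $u=\Theta(\log n/\log\log n)$. Implied constants may depend on $\delta$.

By the prime number theorem there are at least $B/L$ primes in $(B,2B]$. We have $Tuh\leq 4uB/L^2\leq B/L$. Hence we can fix pairwise disjoint sets $C_{s,i}$, for $1\leq s\leq T$ and $1\leq i\leq u$, each consisting of $h$ primes from $(B,2B]$. We call $C_{s,1},\ldots,C_{s,u}$ the \emph{classes of round $s$}.

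Let $\Pi$ be the product of all primes in all classes. Since the product of the primes up to $x$ is at most $4^x$, we have $\Pi\leq 2^{4B}$. The list of primes up to $2B$ and the classes are computed once, by trial division and prefix sums, in time $O(L)$ with $O(B^2)$ processors.

\begin{definition}\label{def:chain}
The \emph{smooth chain} of integers $z_0\geq 1$ and $z_1\geq 0$ is built in rounds $s=1,\ldots,T$. In round $s$, let $j_s$ be the least $j\in\{0,\ldots,B-1\}$ such that every class of round $s$ contains a prime dividing $z_{s-1}+jz_s$. Take the least such prime from each class, let $M_s$ be the product of these $u$ primes, and set
\[z_{s+1}=\frac{z_{s-1}+j_sz_s}{M_s}.\]
If there is no such $j$, the chain \emph{breaks} in round $s$. A chain that never breaks is \emph{complete}.
\end{definition}

The amount by which a complete chain shortens its numbers will be
\[\Gamma=\tfrac12(u-1)\,T\log B=\Theta\!\left(T\,\frac{\log^2 n}{\log\log n}\right).\]

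\begin{proposition}\label{prop:gain}
Let $z_0$ be coprime to $\Pi$, let $0\leq z_1<z_0$, and assume that their smooth chain is complete. Then:
\begin{enumerate}
\item All $z_s$ are positive.
\item $\max\{z_T,z_{T+1}\}\leq 2^{-\Gamma}z_0$.
\item $\gcd(z_s,z_{s+1})$ divides $\gcd(z_{s-1},z_s)$, and the quotient divides $M_s$.
\end{enumerate}
\begin{proof}
If $z_1=0$, then $z_0+jz_1$ is coprime to $\Pi$ for all $j$, and the chain breaks in round $1$. So $z_0,z_1>0$, and positivity follows by induction.

As $j_s<B$ and $M_s>B^u$, we have $z_{s+1}\leq B^{1-u}\max\{z_{s-1},z_s\}$. Two consecutive rounds therefore divide the maximum of the current pair by at least $B^{u-1}$, which gives the second item.

The third item follows from $\gcd(z_{s-1},z_s)=\gcd(z_s,M_sz_{s+1})$.
\end{proof}
\end{proposition}

We can avoid the divisions in Definition \ref{def:chain}. Put $D_s=M_1\cdots M_s$, with $D_0=1$, and
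\begin{equation}\label{eq:matrix}
A_s=\begin{pmatrix}0&M_s\\1&j_s\end{pmatrix},\qquad
\begin{pmatrix}x_s\\y_s\end{pmatrix}=A_s\cdots A_1\begin{pmatrix}z_0\\z_1\end{pmatrix}=D_s\begin{pmatrix}z_s\\z_{s+1}\end{pmatrix}.
\end{equation}
The last equality follows by induction on $s$. A prime $p$ of round $s$ does not divide $D_{s-1}$, since the classes are disjoint. Hence
\begin{equation}\label{eq:test}
p\mid z_{s-1}+jz_s\quad\Longleftrightarrow\quad p\mid x_{s-1}+jy_{s-1}.
\end{equation}
In particular, the outcome of rounds $1,\ldots,s$ (whether the chain breaks, and the matrices if it does not) depends only on the residues of $z_0$ and $z_1$ modulo the primes of these rounds.

\begin{proposition}\label{prop:time}
Given $z_0,z_1<2^n$, we can decide whether their smooth chain is complete, and if so compute all $j_s$, all $M_s$ and the pair $(z_T,z_{T+1})$, in time $O(T)$ with $Bn^{1+o(1)}$ processors.
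\begin{proof}
First reduce $z_0$ and $z_1$ modulo every prime dividing $\Pi$. These are at most $2B$ concurrent long operations. We then maintain the residues of $x_{s-1}$ and $y_{s-1}$ modulo all these primes, and carry out round $s$ as follows.
\begin{enumerate}
\item For every $j<B$ and every prime $p$ of round $s$, evaluate the right-hand side of (\ref{eq:test}) by short arithmetic.
\item For every $j$, take the disjunction of the results within each class, and then the conjunction over the classes. Find the first successful $j$, which is $j_s$, or report that the chain breaks.
\item In each class, find the first prime that passed the test for $j_s$. The $u$ primes found occupy $O(L^2)$ bits, so short arithmetic yields their product $M_s$.
\item For every prime $p$ dividing $\Pi$, compute $x_s=M_sy_{s-1}$ and $y_s=x_{s-1}+j_sy_{s-1}$ modulo $p$ by short arithmetic.
\end{enumerate}
By Lemma \ref{lem:short}, each item takes constant time with $B^2n^{o(1)}\leq n$ processors.

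After round $T$, compute $A_T\cdots A_1$ and $D_T$ along binary trees. All numbers involved have $L^{O(1)}$ bits. By (\ref{eq:matrix}), a constant number of further long operations gives $(z_T,z_{T+1})$. The time spent outside the rounds is $O(L^c\log T)=O(T)$.
\end{proof}
\end{proposition}

It remains to see that complete chains are common. This is where we use that each round has primes of its own.

\begin{proposition}\label{prop:complete}
Let $z_0$ be fixed and coprime to $\Pi$, and let the residue of $z_1$ modulo $\Pi$ be uniformly distributed. Then the smooth chain breaks with probability at most $2T/\sqrt B$.
\begin{proof}
Fix a round $s$. Condition on the residues of $z_1$ modulo the primes of the earlier rounds, with values for which round $s$ is reached. This fixes the matrix $A=A_{s-1}\cdots A_1$. By the Chinese remainder theorem, the residues of $z_1$ modulo the primes of round $s$ are still uniform and independent. It suffices to show that round $s$ now breaks with probability at most $2/\sqrt B$.

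Say that a prime $p$ of round $s$ \emph{hits} $j$ if $p\mid x_{s-1}+jy_{s-1}$. We have $\det A=\pm D_{s-1}$, so $A$ is invertible modulo $p$. Moreover $p\nmid z_0$. As $z_1$ runs through $\mathbb F_p$, the vector $(x_{s-1},y_{s-1})$ is therefore non-zero, and visits $p$ of the $p+1$ lines through the origin of $\mathbb F_p^2$ once each. The equations $x+jy=0$ for $0\leq j<B<p$ define distinct lines. We conclude that:
\begin{itemize}
\item $p$ never hits two different values of $j$;
\item $p$ hits each $j$ with probability $1/p$, except for at most one $j$ that it cannot hit.
\end{itemize}

Call $j$ \emph{blocked} if, in some class of round $s$, more than half of the primes cannot hit it. Each class blocks at most one value, so at least $B-u\geq B/2$ values are not blocked.

Let $E_{j,i}$ be the event that some prime in $C_{s,i}$ hits $j$, and let $E_j=\bigcap_{i=1}^uE_{j,i}$. If $j$ is not blocked, then
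\[\Pr[E_{j,i}]\geq 1-\left(1-\frac1{2B}\right)^{h/2}\geq 1-e^{-h/(4B)}\geq\frac{h}{8B}\geq L^{-c-5}.\]
Different classes are independent, so $\Pr[E_j]\geq L^{-(c+5)u}\geq B^{-1/2}$ by the choice of $u$. Thus the number $X$ of those $j<B$ for which $E_j$ occurs satisfies $\E[X]\geq\sqrt B/2$.

Now let $j\neq j'$, and let $\pi_p$ and $\pi'_p$ be the probabilities that $p$ hits $j$ and $j'$, respectively. The probability that neither $E_{j,i}$ nor $E_{j',i}$ occurs is
\[\prod_{p\in C_{s,i}}(1-\pi_p-\pi'_p)\leq\prod_{p\in C_{s,i}}(1-\pi_p)\prod_{p\in C_{s,i}}(1-\pi'_p).\]
Two events have the same covariance as their complements, so $\Pr[E_{j,i}\cap E_{j',i}]\leq\Pr[E_{j,i}]\Pr[E_{j',i}]$. Multiplying over the classes gives $\Pr[E_j\cap E_{j'}]\leq\Pr[E_j]\Pr[E_{j'}]$. Hence $\operatorname{Var}(X)\leq\E[X]$, and Chebyshev's inequality yields
\[\Pr[X=0]\leq\frac1{\E[X]}\leq\frac2{\sqrt B}.\qedhere\]
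\end{proof}
\end{proposition}

To make the residues of a given number $b$ random without making $b$ longer, we multiply it by a random number modulo $a$. We choose the multiplier to be a square, because this will preserve Jacobi symbols in Section \ref{sec:jacobi}. The proof is the classical completion argument of \name{P\'olya} and \name{Vinogradov}.

\begin{proposition}\label{prop:random}
Let $a<2^n$ be $2B$-rough, and let $b\geq 0$ satisfy $a/\gcd(a,b)\geq 2^{\sqrt n}$. Let $r$ be uniform in $\{1,\ldots,2^{2n}\}$, and let $z=r^2b\bmod a$. Then the total variation distance of $z\bmod\Pi$ from the uniform distribution is $o(1)$, uniformly in $a$ and $b$.
\begin{proof}
Write $a=gm$ and $b=gb'$ with $g=\gcd(a,b)$. Then $z=gz'$, where $z'=r^2b'\bmod m$. As $g$ is coprime to $\Pi$, it suffices to consider $z'$. At the cost of $2^{-n}$ in total variation we may assume that $r$ is uniform modulo $m$.

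Write $e(t)=\exp(2\pi it)$. Since $m$ is odd and coprime to $b'$, the evaluation of quadratic Gauss sums gives
\[\left|\E\, e(kb'r^2/m)\right|=\sqrt{\gcd(k,m)/m}\qquad\text{for all integers }k.\]
Let $S$ be the intersection of a residue class modulo $\Pi$ with $\{0,\ldots,m-1\}$. By Fourier inversion,
\[\Pr[z'\in S]=\sum_{k\bmod m}\left(\frac1m\sum_{x\in S}e(-kx/m)\right)\E\,e(kb'r^2/m).\]
The term $k=0$ is $|S|/m$, which differs from $1/\Pi$ by at most $1/m$.

For $k\neq 0$, let $\ell\equiv k\Pi\pmod m$ with $0<|\ell|<m/2$. As $\Pi$ is coprime to $m$, this is a bijection of the non-zero residues, and $\gcd(\ell,m)=\gcd(k,m)$. The inner sum is a geometric series with ratio $e(-\ell/m)$, so the bracket has absolute value at most $1/(2|\ell|)$. The terms with $k\neq 0$ thus contribute at most
\[\frac1{\sqrt m}\sum_{\ell=1}^{m}\frac{\sqrt{\gcd(\ell,m)}}{\ell}
\leq\frac1{\sqrt m}\sum_{d\mid m}\frac{1+\ln m}{\sqrt d}\leq m^{-1/2+o(1)},\]
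because $m$ has $m^{o(1)}$ divisors.

So every residue class has probability within $m^{-1/3}$ of $1/\Pi$. Summing over the classes gives at most $2^{4B-\sqrt n/3}$, which tends to $0$ since $B\leq n^{1/4}+1$.
\end{proof}
\end{proposition}

\begin{corollary}\label{cor:complete}
Under the assumptions of Proposition \ref{prop:random}, the smooth chain of $a$ and $r^2b\bmod a$ is complete with probability at least $1/2$.
\begin{proof}
With $a$ fixed, completeness depends only on the second number modulo $\Pi$. By Propositions \ref{prop:complete} and \ref{prop:random}, the chain breaks with probability at most $2T/\sqrt B+o(1)=o(1)$.
\end{proof}
\end{corollary}

\section{Short rounds versus long operations}

A smooth chain consists of $T$ rounds of constant duration. We chose $T$ so large that the long operations needed to prepare a chain take no more time than the chain itself.

\begin{definition}\label{def:phase}
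Let $2B\leq Y\leq n^3$. A \emph{$Y$-phase} transforms a pair $(a,b)$ with $1\leq a<2^n$ and $0\leq b<2^n$ in three steps.
\begin{enumerate}
\item Replace $a$ by $\rough_Y(a)$.
\item Draw $r$ uniformly from $\{1,\ldots,2^{2n}\}$, and replace $b$ by $r^2b\bmod a$.
\item If the smooth chain of $a$ and $b$ is complete, replace $(a,b)$ by $(z_T,z_{T+1})$.
\end{enumerate}
A \emph{$Y$-run} consists of $N=8\lceil n/\Gamma\rceil$ consecutive $Y$-phases with independent random choices.
\end{definition}

By Proposition \ref{prop:gain}, a phase again produces a pair of the required kind, and never increases $a$. By Lemma \ref{lem:strip} and Proposition \ref{prop:time} it takes time $O(T)$ with $Yn^{1+o(1)}$ processors. A run therefore takes time
\begin{equation}\label{eq:run}
O(NT)=O\!\left(\frac{nT}{\Gamma}+T\right)=O\!\left(\frac{n\log\log n}{\log^2 n}\right).
\end{equation}
We follow its progress by means of the number $G=\rough_Y(\gcd(a,b))$.

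\begin{proposition}\label{prop:run}
Steps 1 and 3 of a phase leave $G$ unchanged. Step 2 multiplies $G$ by a divisor of $\gcd(a,r)^2$. At the end of a run, $a/G<2^{\sqrt n}$ holds with probability at least $1-e^{-N/8}$.
\begin{proof}
Step 1 only removes primes up to $Y$. Step 3 preserves $G$ by Proposition \ref{prop:gain}, as the $M_s$ are $Y$-smooth. During step 2 the number $a$ is $Y$-rough, so that $G=\gcd(a,b)$. The new value $\gcd(a,r^2b)$ is a multiple of $\gcd(a,b)$ and divides $\gcd(a,b)\gcd(a,r)^2$. In particular, $a/G$ never increases.

Call a phase \emph{successful} if $a/G<2^{\sqrt n}$ holds after its first step, or if its chain is complete. By Corollary \ref{cor:complete}, each phase is successful with probability at least $1/2$, whatever happened before. The number of successful phases thus stochastically dominates a binomial variable with parameters $N$ and $1/2$. By Hoeffding's inequality it is at least $N/4$ with probability at least $1-e^{-N/8}$.

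Each complete chain divides $a$ by at least $2^\Gamma$, so there are at most $n/\Gamma<N/4$ of them. If $N/4$ phases are successful, one of them must therefore have had $a/G<2^{\sqrt n}$, and this remains true until the end.
\end{proof}
\end{proposition}

A multiplier $r$ may share a factor with $a$, and then $G$ grows. We do not try to prevent this. The unwanted factors are few enough for Euclid's algorithm to remove them afterwards.

\begin{theorem}\label{theo:main}
For every $\varepsilon>0$, a Las Vegas CRCW PRAM with $n^{1+\varepsilon}$ processors computes the greatest common divisor of two $n$-bit integers in expected time $O(n\log\log n/\log^2 n)$.
\begin{proof}
Choose $\delta\leq\min\{\varepsilon/2,1/4\}$ and $Y=2B$. We may assume that the inputs $a_0,b_0$ are positive. Let $G_0=\rough_Y(\gcd(a_0,b_0))$. Lemma \ref{lem:strip} yields the exponents of all primes up to $Y$ in $a_0$ and $b_0$, and hence the $Y$-smooth part of their greatest common divisor. It remains to find $G_0$.

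Perform a $Y$-run on $(a_0,b_0)$. Let $(a,b)$ be the resulting pair, let $G$ be its value as above, and put $a'=\rough_Y(a)$. Compute
\[d=\gcd(\gcd(a',a_0),b_0)\]
by two applications of Euclid's algorithm, using one long operation per division.

By Proposition \ref{prop:run}, $G_0$ divides $G$, which divides $a'$. So $G_0$ divides $d$. Conversely, $d$ is a $Y$-rough common divisor of $a_0$ and $b_0$. Thus $d=G_0$ for every outcome of the random choices.

\begin{claim}
$\E[\log(a/G_0)]=O(\sqrt n+NL)$.
\end{claim}

\begin{proof}
We have $\log(a/G_0)=\log(a/G)+\log(G/G_0)$. By Proposition \ref{prop:run}, the first summand has expectation at most $\sqrt n+ne^{-N/8}$. This is $O(\sqrt n)$, since $N\geq n/L^{O(1)}$.

For the second summand, consider step 2 of any phase, and condition on the first entry $\tilde a$ of the pair at that moment. Every positive integer $q$ divides $r$ with probability at most $1/q$. Hence
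\[\E[\log\gcd(\tilde a,r)]\leq\sum_{p\mid\tilde a}\sum_{k\geq 1}\frac{\log p}{p^k}=\sum_{p\mid\tilde a}\frac{\log p}{p-1}=O(L).\]
Indeed, the primes up to $n$ contribute $O(L)$ by Mertens' theorem, and each of the at most $n$ larger prime factors of $\tilde a$ contributes $O(L/n)$. By Proposition \ref{prop:run}, summing over the $N$ phases gives $\E[\log(G/G_0)]=O(NL)$.
\end{proof}

In both applications of Euclid's algorithm, the two arguments are multiples of $G_0$ and one of them is at most $a$. So they need $O(1+\log(a/G_0))$ divisions. By the claim, their expected time is
\[O\bigl((\sqrt n+NL)L^c\bigr)=O(\sqrt n\,L^c+NT).\]
Together with (\ref{eq:run}) this proves the time bound. At no point do we use more than $Bn^{1+o(1)}\leq n^{1+\varepsilon}$ processors.
\end{proof}
\end{theorem}

Randomness can be traded for non-uniformity, by the argument of \name{Adleman} \cite{adleman}.

\begin{corollary}\label{cor:circuits}
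The greatest common divisor of two $n$-bit integers is computed by Boolean circuits of polynomial size, unbounded fan-in and depth $O(n\log\log n/\log^2 n)$.
\begin{proof}
Stop the algorithm after twice the bound on its expected time. On every input it has then given the correct answer with probability at least $1/2$, and otherwise no answer. Run $2n+1$ independent copies concurrently. There are at most $2^{2n}$ inputs, so some choice of all random bits makes at least one copy succeed on every input. Fix this choice, and let all successful copies write their common answer.

A CRCW PRAM with polynomially many processors and time $t\leq n^{O(1)}$ is simulated by unbounded fan-in circuits of polynomial size and depth $O(t)$ \cite{sv}. This covers our word operations, since every function of $O(\log n)$ bits has circuits of constant depth and polynomial size.
\end{proof}
\end{corollary}

\section{Jacobi symbols and modular inverses}\label{sec:jacobi}

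Euclid's algorithm is often run for the sake of its by-products: the coefficients expressing the greatest common divisor, and the signs that make up a Jacobi symbol. Both can be read off from a run, provided that no unwanted common factor ever appears. We ensure this by spending more processors on the first step of each phase.

\begin{definition}
$\mathrm{ExtGCD}$ takes positive integers $a_0,b_0$ and returns integers $v,w$ with $va_0+wb_0=\gcd(a_0,b_0)$. $\mathrm{Jacobi}$ takes positive integers $a_0,b_0$ with $a_0$ odd and returns the Jacobi symbol $\jac{b_0}{a_0}$.
\end{definition}

\begin{theorem}\label{theo:jacobi}
On $n$-bit inputs, $\mathrm{ExtGCD}$ and $\mathrm{Jacobi}$ have Las Vegas algorithms with polynomially many processors and expected time $O(n\log\log n/\log^2 n)$ on a CRCW PRAM, and $O(n\log\log n/\log n)$ on an EREW PRAM.
\end{theorem}

The second bound follows from the first by simulation. It is the bound obtained for the greatest common divisor in \cite{sorenson10}, so the question raised there has a positive answer. The argument for Corollary \ref{cor:circuits} gives circuits for both problems as well, if we let only the first successful copy answer.

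We prove the first bound through four lemmata. From now on $Y=n^3$, and \emph{smooth} means $Y$-smooth. We call a computation \emph{fast} if it takes polylogarithmic time with polynomially many processors. Listing the primes up to $Y$ is fast.

By Theorem \ref{theo:main} we may assume that $a_0$ and $b_0$ are coprime. Otherwise the Jacobi symbol is $0$, and for $\mathrm{ExtGCD}$ we can divide both inputs by their greatest common divisor. Call a $Y$-run on $(a_0,b_0)$ \emph{clean} if its final pair $(a,b)$ is coprime and has $a<2^{\sqrt n}$.

\begin{lemma}\label{lem:clean}
A clean run can be found in expected time $O(n\log\log n/\log^2 n)$. In a clean run, all pairs that occur are coprime, including the pairs $(z_s,z_{s+1})$ inside complete chains. Each multiplier $r$ is coprime to the modulus $a$ of its phase.
\begin{proof}
Steps 1 and 3 preserve coprimality, the latter in every round by Proposition \ref{prop:gain}. Step 2 preserves it if $\gcd(a,r)=1$. If instead $\gcd(a,r)>1$, then $G>1$ afterwards, because $a$ is $Y$-rough. By Proposition \ref{prop:run} the final pair is then not coprime. This proves the statements about clean runs.

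In step 2, the number $a$ has at most $n$ prime factors, all greater than $n^3$. So $\gcd(a,r)>1$ has probability at most $n^{-2}$. By Proposition \ref{prop:run}, a run is clean with probability at least $1-Nn^{-2}-e^{-N/8}\geq 1/2$.

To test a run, check the size of $a$, and if it is small enough apply Euclid's algorithm. This takes $O(\sqrt n)$ long operations. We repeat until a run passes the test.
\end{proof}
\end{lemma}

We keep the record of the clean run: the pairs before and after every step, the multipliers, and all $j_s$ and $M_s$. By (\ref{eq:matrix}), all members of all complete chains can be recovered from this record by one fast computation.

\begin{lemma}\label{lem:smoothinverse}
Let $\sigma,x<2^n$ be coprime positive integers, with $\sigma$ smooth. Computing $x^{-1}\bmod\sigma$ and $\sigma^{-1}\bmod x$ is fast.
\begin{proof}
Factor $\sigma$ by Lemma \ref{lem:strip}. Modulo one of its prime powers $p^k$, we can invert any unit $y$ by searching for the inverse $t$ modulo $p$, and then applying Newton's step $t\mapsto t(2-yt)$ modulo $p^k$ for $O(L)$ times. Do this for $y=x$ and $y=\sigma/p^k$. The Chinese remainder formula then yields $v$ with $vx\equiv 1\pmod\sigma$. Finally, $(1-vx)/\sigma$ is an inverse of $\sigma$ modulo $x$.
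\end{proof}
\end{lemma}

\begin{lemma}
Given the record of a clean run, $\mathrm{ExtGCD}(a_0,b_0)$ can be computed in time $\sqrt n\,L^{O(1)}$ with polynomially many processors.
\begin{proof}
Let $m=\rough_Y(a_0)$, so that every smooth number is invertible modulo $m$. Modulo $m$, the three steps of a phase multiply the column vector with entries $a,b$ by the matrices
\[\begin{pmatrix}\sigma^{-1}&0\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\-\lfloor r^2b/a\rfloor&r^2\end{pmatrix},\qquad
D_T^{-1}A_T\cdots A_1.\]
Here $\sigma$ is the smooth part removed in step 1, and the third matrix is omitted if the chain breaks. By Lemma \ref{lem:smoothinverse}, computing these matrices for all phases concurrently is fast. So is multiplying them along a binary tree.

As $a_0\equiv 0\pmod m$, we obtain $\alpha,\beta$ such that the final pair satisfies $a\equiv\alpha b_0$ and $b\equiv\beta b_0\pmod m$. The extended Euclidean algorithm finds $\lambda,\mu$ with $\lambda a+\mu b=1$ in $O(\sqrt n)$ long operations. Then $\lambda\alpha+\mu\beta$ is an inverse of $b_0$ modulo $m$.

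The number $a_0/m$ is smooth. Lemma \ref{lem:smoothinverse} supplies the inverse of $b_0$ modulo $a_0/m$, as well as the coefficients for the Chinese remainder theorem with the moduli $m$ and $a_0/m$. This gives $w$ with $wb_0\equiv 1\pmod{a_0}$, and we put $v=(1-wb_0)/a_0$.
\end{proof}
\end{lemma}

\begin{lemma}
Given the record of a clean run, $\mathrm{Jacobi}(a_0,b_0)$ can be computed in time $\sqrt n\,L^{O(1)}$ with polynomially many processors.
\begin{proof}
The numbers in a run may be even. For coprime $x\geq 1$ and $y\geq 0$ we therefore use the sign $[x,y]=\jac{y}{x'}$, where $x'$ is the odd part of $x$. It is multiplicative in both arguments and depends on $y$ only modulo $x$. For coprime positive $x=2^kx'$ and $y=2^\ell y'$ with $x',y'$ odd, quadratic reciprocity gives
\[[x,y]\,[y,x]=\rho(x,y),\qquad\text{where}\qquad
\rho(x,y)=\jac{2}{x'}^{\ell}\jac{2}{y'}^{k}(-1)^{(x'-1)(y'-1)/4}.\]
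Computing $\rho(x,y)$ is fast, as it only requires $k$, $\ell$ and the residues of $x'$ and $y'$ modulo $8$. If $x$ is smooth, then computing $[x,y]$ is fast: Factor $x$, and evaluate the Legendre symbols modulo its odd prime factors by exhaustive search. By reciprocity, the same holds if $y$ is smooth.

We now follow $[a,b]$ through the run. All symbols below are defined by Lemma \ref{lem:clean}. If step 1 removes the smooth part $\sigma$, then
\[[a,b]=[\sigma,b]\,[a/\sigma,b].\]
Step 2 leaves $[a,b]$ unchanged, because $r$ is coprime to $a$. In a complete chain we have $M_sz_{s+1}\equiv z_{s-1}\pmod{z_s}$. Thus $M_s$ is coprime to $z_s$, and
\[[z_{s-1},z_s]=\rho(z_{s-1},z_s)\,[z_s,z_{s-1}]=\rho(z_{s-1},z_s)\,[z_s,M_s]\,[z_s,z_{s+1}].\]

Hence $\jac{b_0}{a_0}=[a_0,b_0]$ is the product of the symbol of the final pair and of $O(NT)$ signs, each of which is a value of $\rho$ or a symbol with a smooth argument. Evaluating all these signs concurrently and multiplying them is fast. The final pair has $a<2^{\sqrt n}$, so the usual algorithm based on reciprocity computes its symbol with $O(\sqrt n)$ divisions.
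\end{proof}
\end{lemma}

\begin{thebibliography}{99}

\bibitem{adleman} L.~M.~Adleman. Two theorems on random polynomial time. In \emph{Proc.\ 19th FOCS}, 75--83, 1978.

\bibitem{ak} L.~M.~Adleman and K.~Kompella. Using smoothness to achieve parallelism. In \emph{Proc.\ 20th STOC}, 528--538, 1988.

\bibitem{bh} P.~Beame and J.~H{\aa}stad. Optimal bounds for decision problems on the CRCW PRAM. \emph{J.~ACM} 36, 643--670, 1989.

\bibitem{bgh} A.~Borodin, J.~von zur Gathen and J.~Hopcroft. Fast parallel matrix and GCD computations. \emph{Information and Control} 52, 241--256, 1982.

\bibitem{cdl} A.~Chiu, G.~Davida and B.~Litow. Division in logspace-uniform $\NC^1$. \emph{RAIRO Theoretical Informatics and Applications} 35, 259--275, 2001.

\bibitem{chor} B.~Chor and O.~Goldreich. An improved parallel algorithm for integer GCD. \emph{Algorithmica} 5, 1--10, 1990.

\bibitem{cook} S.~A.~Cook. A taxonomy of problems with fast parallel algorithms. \emph{Information and Control} 64, 2--22, 1985.

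\bibitem{hab} W.~Hesse, E.~Allender and D.~A.~Mix Barrington. Uniform constant-depth threshold circuits for division and iterated multiplication. \emph{J.~Comput.\ System Sci.} 65, 695--716, 2002.

\bibitem{kmr} R.~Kannan, G.~Miller and L.~Rudolph. Sublinear parallel algorithm for computing the greatest common divisor of two integers. \emph{SIAM J.~Comput.} 16, 7--16, 1987.

\bibitem{kr} R.~M.~Karp and V.~Ramachandran. Parallel algorithms for shared-memory machines. In \emph{Handbook of Theoretical Computer Science}, Vol.~A, 869--941. Elsevier, 1990.

\bibitem{lehmer} D.~H.~Lehmer. Euclid's algorithm for large numbers. \emph{Amer.\ Math.\ Monthly} 45, 227--233, 1938.

\bibitem{ms} S.~Meyer Eikenberry and J.~P.~Sorenson. Efficient algorithms for computing the Jacobi symbol. \emph{J.~Symbolic Comput.} 26, 509--523, 1998.

\bibitem{nep} V.~A.~Nepomnja\v{s}\v{c}i\u{\i}. Rudimentary predicates and Turing calculations. \emph{Soviet Math.\ Dokl.} 11, 1462--1465, 1970.

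\bibitem{ss} A.~Sch\"onhage and V.~Strassen. Schnelle Multiplikation gro{\ss}er Zahlen. \emph{Computing} 7, 281--292, 1971.

\bibitem{sedjelmaci} S.~M.~Sedjelmaci. A parallel extended GCD algorithm. \emph{J.~Discrete Algorithms} 6, 526--538, 2008.

\bibitem{sorenson94} J.~P.~Sorenson. Two fast GCD algorithms. \emph{J.~Algorithms} 16, 110--144, 1994.

\bibitem{sorenson10} J.~P.~Sorenson. A randomized sublinear time parallel GCD algorithm for the EREW PRAM. \emph{Inform.\ Process.\ Lett.} 110, 198--201, 2010. arXiv:0907.0718.

\bibitem{sv} L.~Stockmeyer and U.~Vishkin. Simulation of parallel random access machines by circuits. \emph{SIAM J.~Comput.} 13, 409--422, 1984.

\bibitem{wtm} K.~Weber, V.~Trevisan and L.~F.~Martins. A modular integer GCD algorithm. \emph{J.~Algorithms} 54, 152--167, 2005.

\end{thebibliography}

\end{document}
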